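\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\DA}{\mathcal{DA}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\La}{\Lambda}
\newcommand{\db}{\bar\partial_b}
\newcommand{\chom}{\mathcal{H}om}

\begin{document}

\title[The codimension-three theorem]{A direct proof of the codimension-three theorem for microdifferential systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

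\section{Introduction}

In this paper we give a short proof of the codimension-three conjecture for holonomic microdifferential systems, which was first proved by Kashiwara and Vilonen \cite{KV}. We obtain it from a statement about modules over a commutative ring, which they left as a conjecture and which turns out to have a direct proof.

Let $X$ be a complex manifold, $\cE_X$ the ring of microdifferential operators, and $\cE_X(0)$ the subring of operators of order at most zero. We keep the conventions of \cite[Remark 2.1 and \S5.1]{KV}: we work with conic sets away from the zero section, so that all sheaves live on the projective cotangent bundle $\bP^*X$. (As there, the zero section is dealt with by the usual dummy variable; see \cite[Appendix A]{KK}.) A \emph{lattice} in a coherent $\cE_X$-module is a coherent $\cE_X(0)$-submodule which generates it.

Fix an open set $U\subset\bP^*X$, a closed Lagrangian analytic subset $\La\subset U$, and a closed analytic subset $Y\subset\La$ of codimension \emph{at least three} in $\La$. The results to be proved are \cite[Theorems 1.1 and 1.2]{KV}:

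\begin{thm}\label{regular}
Restriction to $U\setminus Y$ is an equivalence from the category of regular holonomic $\cE_X|_U$-modules supported in $\La$ to the category of regular holonomic $\cE_X|_{U\setminus Y}$-modules supported in $\La\setminus Y$.
\end{thm}

\begin{thm}\label{main}
Every holonomic $\cE_X|_{U\setminus Y}$-module which is supported in $\La\setminus Y$ and has a lattice is the restriction of a unique holonomic $\cE_X|_U$-module supported in $\La$.
\end{thm}

The microlocal Riemann--Hilbert correspondence \cite{W} translates the first theorem into one about microlocal perverse sheaves. The second does not assume regularity.

For a complex manifold $Z$, let $\cA_Z$ be the sheaf of series $\sum_{k\ge0}f_kt^k$ with holomorphic coefficients which locally satisfy $|f_k|\le C^{k+1}k!$ for some $C$. A finite projection, of the kind used in \cite{SKK,KV}, turns a lattice into a coherent $\cA_Z$-module. Both theorems then follow from the next one, which is \cite[Conjecture 1.8]{KV}.

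\begin{thm}\label{comm}
Let $Y$ be a closed analytic subset of codimension at least three in a complex manifold $Z$, and let $j\colon Z\setminus Y\to Z$ be the inclusion. For every reflexive coherent $\cA_{Z\setminus Y}$-module $\cN$, the $\cA_Z$-module $j_*\cN$ is coherent and reflexive.
\end{thm}

With $\cO_Z$ in place of $\cA_Z$ this is the theorem of Trautmann, Frisch--Guenot and Siu \cite{T,FG,S1}, which answered a question of Serre \cite{Se}. Kashiwara and Vilonen start from that theorem and pass to $\cO_Z[[t]]$ by a stabilization argument for the biduals of $\cN/t^k\cN$. They then use duality and the solution of a conjecture of Quillen to find a free formal lattice. Finally they prove convergence by means of Bungart's Oka principle and estimates for a matrix factorization. Petit's version for DQ-modules \cite{P} also rests on their theorem for $\cO_Z[[t]]$.

We need none of these steps, nor the theorem of Trautmann, Frisch--Guenot and Siu. We slice $Z$ by a family of two-dimensional balls, with $\cN$ locally free along their boundaries. On the boundary sphere, sections of $\cN$ are solutions of an equation $(\db+\alpha)u=0$. Inverting one operator reduces this equation to a linear system whose coefficients are sections of $\cA$ on the parameter space. Because $Y$ has codimension at least three, most of the balls miss $Y$, and for these Cartan's theorems show that the system has finite rank. Finite rank means the vanishing of minors. It can therefore be checked with formal series, and it spreads to all parameters by analytic continuation. This produces enough sections to extend $\cN$. The factorial growth condition enters only through the elementary Lemma~\ref{growth}.

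Several ideas are borrowed. Passing from good slices to all slices is the principle of the Hartogs type theorems for sheaves \cite{S2}. The use of minors together with a countability argument is modelled on Levi's extension of meromorphic functions \cite{Le}. The link between fillability in real dimension three and finite rank or Fredholm conditions comes from the work of Burns and Epstein on CR structures \cite{BE,E}. The integral kernel of section~\ref{sec:sections} is Henkin's \cite{H}, and the operators $\tau_\psi$ there imitate the Toeplitz operators of \cite{V}.

Sections~\ref{sec:E}--\ref{sec:finite} contain standard material on $\cE_X$, on $\cA_Z$, and on finite projections. We include enough proofs that no result of \cite{KV} is needed. In section~\ref{sec:main} we deduce Theorems~\ref{regular} and~\ref{main} from Theorem~\ref{comm}. Section~\ref{sec:comm} reduces Theorem~\ref{comm} to the existence of sections, and section~\ref{sec:sections}, which contains the new argument, constructs them. Section~\ref{sec:open} has some closing remarks.

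\section{Background on microdifferential operators}\label{sec:E}

In this section we list what we use from the general theory; see \cite[Chapter II]{SKK}, \cite[Chapters I and II]{Sch} and \cite{KK}. Put $n=\dim X$ and $\cE=\cE_X$. Lagrangian subsets of $\bP^*X$ have dimension $n-1$.

\begin{enumerate}
\item[(E1)] The rings $\cE$ and $\cE(0)$ are coherent with Noetherian stalks, and increasing sequences of coherent submodules of a coherent module are locally stationary. The stalks of $\cE(0)$ are local rings.
\item[(E2)] The support of a coherent $\cE$-module is analytic and involutive. In particular it is empty if its dimension is less than $n-1$.
\item[(E3)] Let $\cM$ be holonomic with support in $\La$, and let $j$ be the inclusion of the complement of an analytic subset of codimension at least two in $\La$. Then $\cM\simeq j_*j^{-1}\cM$ \cite[Theorem 1.2.2]{KK}.
\item[(E4)] Given $p\in\La$, a quantized contact transformation makes $p$ an isolated point of its fibre under $\La\to X$ \cite[Corollary 1.6.4]{KK}.
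\item[(E5)] A regular holonomic module has a global lattice, and a holonomic module which is regular on a dense open subset of its support is regular \cite[\S1.1 and Theorem 5.1.6]{KK}.
\end{enumerate}

On $\Omega=\{\xi_n\ne0\}\subset\bP^*\C^n$ we use the coordinates $x=(x_1,\dots,x_{n-1})$ and $v=(v_1,\dots,v_n)$, where $v_i=\xi_i/\xi_n$ for $i<n$ and $v_n=x_n$. Set
\[
\rho(x,v)=x,\qquad t=\partial_n^{-1},\qquad V_i=t\partial_i\quad(i<n),\qquad V_n=x_n .
\]
The sections of $\cE(0)$ are given by the total symbols $\sum_{k\ge0}p_k(x,v)t^k$ with $|p_k|\le C^{k+1}k!$ locally. We have $t\cE(0)=\cE(0)t$ and $\cE(0)/t\cE(0)=\cO_\Omega$. Call $P\in\cE(0)_q$ \emph{$v_k$-regular of order $d$} if $p_0$, restricted to the $v_k$-line through $q$, vanishes at $q$ to the finite order $d\ge0$. Our last input is the division theorem \cite[Chapter II, \S2.2]{SKK}, \cite[Chapter I, \S2]{Sch}.

\begin{enumerate}
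\item[(E6)] If $P$ is $v_k$-regular of order $d$, then every $Q\in\cE(0)_q$ is uniquely of the form $Q'P+Q''$, with $Q',Q''\in\cE(0)_q$ and with the symbol of $Q''$ a polynomial of degree less than $d$ in $v_k$. The same holds with $PQ'$ in place of $Q'P$.
\end{enumerate}

Let $R_k\subset\cE(0)_q$ be the subring of operators whose symbol does not depend on $v_{k+1},\dots,v_n$. Thus $R_n=\cE(0)_q$, and $R_0$ is the stalk of $\cA_{\C^{n-1}}$ at $\rho(q)$.

\begin{lem}\label{division}
{\rm(i)} If $P\in R_k$ is $v_k$-regular of order $d$, then
\[
R_k=R_kP+\sum_{i<d}R_{k-1}V_k^i .
\]
{\rm(ii)} Every left ideal $I\subset R_k$ satisfies $R_nI\cap R_k=I$. In particular $R_k$ is left Noetherian.
\end{lem}

\begin{proof}
Commutators with $x_l$ ($l<n$) and with $\partial_n$ differentiate the symbol in $\xi_l$ and in $x_n$, up to sign. The uniqueness in (E6) therefore shows that $Q',Q''\in R_k$ when $P,Q\in R_k$. This gives (i). For $P=V_k-v_k(q)$ it gives $R_k=PR_k\oplus R_{k-1}$. Hence there is a right $R_k$-linear retraction $R_n\to R_k$, and (ii) follows.
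\end{proof}

\section{The commutative ring and its modules}\label{sec:A}

In this section we collect the basic properties of $\cA=\cA_Z$. For a Banach space $E$, let $\cA(Z;E)$ be the space of series $\sum f_kt^k$, with $f_k\colon Z\to E$ holomorphic, such that on each compact set $\|f_k\|\le C^{k+1}k!$ for some $C$. Since $i!\,k!\le(i+k)!$, continuous bilinear maps extend to such series. Division by $t$ preserves the estimate, so $\cA/t^k\cA=\cO[t]/(t^k)$.

\begin{lem}\label{growth}
{\rm(i)} If $E$ is a Banach algebra, $f\in\cA(Z;E)$, and $f_0$ takes invertible values, then $f$ is invertible in $\cA(Z;E)$.

{\rm(ii)} Let $Z'\subset Z$ be an open set for which $\cO(Z)\to\cO(Z')$ is bijective. If $\cN$ is the kernel of a morphism $\cA_Z^p\to\cA_Z^q$, then $\cN(Z)\to\cN(Z')$ is bijective.
\end{lem}

\begin{proof}
(i) We may assume that $f=1-g$ with $g_0=0$. On a compact set $\|g_k\|\le C^kk!$. For $k\ge1$ the coefficient of $t^k$ in $\sum_ig^i$ is then a sum of $2^{k-1}$ products, each of norm at most $C^kk!$.

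(ii) By the open mapping theorem, the supremum of a holomorphic function on a compact subset of $Z$ is bounded by a fixed multiple of its supremum on a fixed compact subset of $Z'$. So $\cA(Z)=\cA(Z')$, and we take kernels.
\end{proof}

By Lemmas~\ref{division}(ii) and~\ref{growth}(i), the stalks of $\cA$ are Noetherian local domains.

\begin{lem}\label{criterion}
{\rm(i)} Let $\cN$ be an $\cA$-module with finitely generated stalks and no $t$-torsion, such that $\cN/t\cN$ is $\cO$-coherent. Then $\cN$ is locally finitely presented, and it is locally free wherever $\cN/t\cN$ is.

{\rm(ii)} The ring $\cA$ is coherent.
\end{lem}

\begin{proof}
(i) Lift local generators of $\cN/t\cN$. By Nakayama's lemma we get an epimorphism $\cA^p\to\cN$. Its kernel $\cK$ has $\cK/t\cK=\ker(\cO^p\to\cN/t\cN)$, so $\cK$ satisfies the same hypotheses as $\cN$. Hence $\cK$ is locally finitely generated, and it vanishes if we started from a basis.

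(ii) Identify $Z$ locally with $\{v=0\}\subset\Omega$, and let $\cI\subset\cA$ be a finitely generated ideal. By Lemma~\ref{division}(ii), $\cA/\cI$ embeds in $(\cE(0)/\cE(0)\cI)|_Z$. By (E1) its $t$-torsion is therefore locally killed by some $t^{\nu-1}$, whence $\cI\cap t^\nu\cA\subset t\cI$. So $\cI/t\cI=\cI'/t\cI'$, where $\cI'$ is the image of $\cI$ in $\cO[t]/(t^\nu)$. This sheaf is $\cO$-coherent, and (i) applies to $\cI$.
\end{proof}

We write $\cN^*=\chom_\cA(\cN,\cA)$, and call $\cN$ \emph{reflexive} if it is coherent and $\cN\to\cN^{**}$ is an isomorphism. As over any Noetherian domain, this holds exactly when $\cN$ is locally the kernel of a morphism $\cA^p\to\cA^q$. Duals of coherent modules are reflexive. If $\cN$ and $\cN'$ are reflexive, so are $\chom_\cA(\cN,\cN')$ and the kernel of any morphism $\cA^p\to\cN$. Sections of a reflexive module satisfy the identity theorem, and by Lemma~\ref{growth}(ii) they extend uniquely across analytic sets of codimension at least two.

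\begin{lem}\label{free}
A reflexive module $\cN$ is locally free outside an analytic set of codimension at least two.
\end{lem}

\begin{proof}
Locally $\cN\subset\cA^p$, and the quotient has no $t$-torsion. Thus $\cN/t\cN\subset\cO^p$ is a torsion-free coherent $\cO$-module. Such a module is locally free outside codimension two, and Lemma~\ref{criterion}(i) applies.
\end{proof}

\section{Passing through a finite projection}\label{sec:finite}

In this section we relate $\cE(0)$-modules to $\cA$-modules. The method is that of \cite{SKK} and \cite[\S4]{KV}; as in \cite{P}, we argue modulo $t$ where possible.

Let $Z\subset\C^{n-1}$ be open, and let $\DA$ be the subring of $\rho_*\cE(0)|_Z$ generated by $\cA$ and $V_1,\dots,V_n$. For $f\in\cA$ and $i,l<n$ we have
\[
[V_i,f]=t\frac{\partial f}{\partial x_i},\quad
[V_n,f]=t^2\frac{\partial f}{\partial t},\quad
[V_i,V_l]=0,\quad [V_n,V_i]=tV_i .
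\]
The ordered monomials in the $V_k$ span $\DA$ over $\cA$, and their principal symbols show that they are independent. So these relations define $\DA$, and $\DA/t\DA=\cO_Z[v]$. Just as for flat connections, the dual $\cN^*$ of a $\DA$-module is a $\DA$-module under
\[
(V_k\varphi)(u)=[V_k,\varphi(u)]-\varphi(V_ku),
\]
and the map $\cN\to\cN^{**}$ is $\DA$-linear. Put
\[
\mu_0\cN=\cE(0)\otimes_{\rho^{-1}\DA}\rho^{-1}\cN,\qquad
\mu\cN=\cE\otimes_{\cE(0)}\mu_0\cN .
\]

\begin{prop}\label{finite}
{\rm(i)} If $\cN$ is a $\DA$-module which is coherent over $\cA$, then $\mu_0\cN$ is coherent and its support is finite over $Z$.

{\rm(ii)} Let $\cL$ be a coherent $\cE(0)$-module on $\rho^{-1}(Z)$, without $t$-torsion, whose support is finite over $Z$. Then $\rho_*\cL$ is $\cA$-coherent, and $\mu_0\rho_*\cL\to\cL$ is an isomorphism.
\end{prop}

\begin{proof}
(i) Take a local finite presentation of $\cN$ over $\cA$, with generators $u_a$. Adding relations which express each $V_ku_a$ as an $\cA$-combination of the generators gives a finite presentation over $\DA$. So $\mu_0\cN$ is coherent. By Nakayama's lemma it has the same support as
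\[
\mu_0\cN/t\mu_0\cN=\cO_\Omega\otimes_{\rho^{-1}\cO_Z[v]}\rho^{-1}(\cN/t\cN).
\]
By the Cayley--Hamilton theorem this sheaf is killed, locally on $Z$, by a monic polynomial in each $v_k$.

(ii) Put $\bar\cL=\cL/t\cL$. The finite mapping theorem shows that $\rho_*\cL/t\rho_*\cL=\rho_*\bar\cL$ is $\cO_Z$-coherent. In view of Lemma~\ref{criterion}, $\rho_*\cL$ is coherent once each stalk $\cL_q$ is finitely generated over $R_0$.

Suppose that $\cL_q$ is finitely generated over $R_k$, as it is for $k=n$, and let $u$ be one of the generators. There is a monic $f\in\cO_{Z,\rho(q)}[V_k]$ with $f\cL_q\subset t\cL_q$. As $R_k$ is Noetherian, some $t^{\nu-1}$ kills the $t$-torsion of $\cL_q/R_ku$. Then
\[
f^\nu u\in t^\nu\cL_q\cap R_ku\subset tR_ku .
\]
So $u$ is killed by a $v_k$-regular operator $f^\nu-tQ\in R_k$. By Lemma~\ref{division}(i), $R_ku$ is finitely generated over $R_{k-1}$. Hence so is $\cL_q$, and we conclude by descending induction on $k$.

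Modulo $t$, the stalk at $q$ of $\mu_0\rho_*\cL\to\cL$ is the map
\[
\bigoplus_{\rho(q')=\rho(q)}\cO_{\Omega,q}\otimes_{\cO_{Z,\rho(q)}[v]}\bar\cL_{q'}\longrightarrow\bar\cL_q .
\]
Each $\bar\cL_{q'}$ is killed by a Weierstrass polynomial in $v_k-v_k(q')$, for every $k$. If $q'\ne q$, one of these is a unit at $q$ and the summand vanishes. For $q'=q$ the summand is $\bar\cL_q$, by Weierstrass division. So our morphism is bijective modulo $t$. Since $\cL$ has no $t$-torsion, Nakayama's lemma shows that it is bijective.
\end{proof}

\section{Proof of the microlocal theorems}\label{sec:main}

In this section we assume Theorem~\ref{comm}, whose proof occupies the next two sections.

\subsection{Modules with a lattice}
Let $\cM$ be a module as in Theorem~\ref{main}, with lattice $\cL$. By (E3) any extension equals the direct image of $\cM$. So the extension is unique, and it suffices to construct it near a point $p\in Y$.

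By (E4) we may assume that $p$ is the origin of $\Omega$ and is isolated in $\La\cap\{x=0,\ x_n=0\}$. The contact form $dx_n+\sum_{i<n}v_i\,dx_i$ vanishes on $\La$, so $x_n$ is locally constant on $\La\cap\rho^{-1}(0)$. Thus $p$ is isolated in this set too. After shrinking $U$, the set $\La$ is finite over $Z=\rho(U)$. Extending by zero, we may take $U=\rho^{-1}(Z)$. The set $Y'=\rho(Y)$ is analytic of codimension at least three. Let $j\colon Z\setminus Y'\to Z$ be the inclusion.

On $Z\setminus Y'$ put $\cN=\rho_*\cL$. By Proposition~\ref{finite} it is $\cA$-coherent, and $\mu\cN\simeq\cM$ over $Z\setminus Y'$. By Lemma~\ref{criterion}(i), the map $\cN\to\cN^{**}$ is an isomorphism outside a nowhere dense analytic set. The kernel and cokernel of $\mu\cN\to\mu(\cN^{**})$ therefore have supports of dimension less than $n-1$, and they vanish by (E2).

By Theorem~\ref{comm} the $\DA$-module $j_*(\cN^{**})$ is $\cA$-coherent. Hence
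\[
\widetilde\cM=\mu\bigl(j_*(\cN^{**})\bigr)
\]
is a coherent $\cE$-module on $U$ which agrees with $\cM$ over $Z\setminus Y'$. The part of its support outside $\La$ has dimension at most $\dim Y'$, so it is empty by (E2). Finally, (E3) applied to $\La\cap\rho^{-1}(Y')$ shows that $\widetilde\cM$ agrees with $\cM$ on all of $U\setminus Y$. This proves Theorem~\ref{main}.

\subsection{Regular modules}
The restriction functor is fully faithful by (E3). By (E5), a regular holonomic module on $U\setminus Y$ has a lattice, and the extension given by Theorem~\ref{main} is regular. This proves Theorem~\ref{regular}.

\section{The commutative extension theorem}\label{sec:comm}

In this section we prove Theorem~\ref{comm}, postponing one proposition to section~\ref{sec:sections}. We use coordinates $(w,z)\in\C^{m-2}\times\C^2$. Let $B_r$ and $S_r$ be the open ball and the sphere of radius $r$ in $\C^2$, and put $\langle z,\zeta\rangle=z_1\bar\zeta_1+z_2\bar\zeta_2$. In the next two statements $W$ is a polydisc centred at $0\in\C^{m-2}$, and $Y=Y_0\times\{0\}$ with $Y_0$ a proper analytic subset of $W$.

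A \emph{cap} of $B_r$ is a set
\[
C=\{z\in B_r\mid\operatorname{Re}\langle z,p\rangle>c\},\qquad |p|=1,\quad 0<c<r .
\]
If two caps meet, their intersection is convex and reaches $S_r$, because a nonempty intersection of two open half-spaces is unbounded.

\begin{lem}\label{hartogs}
Let $\cN$ be reflexive on $(W\times B_r)\setminus Y$, and let $0<r_0<r$. Every section of $\cN$ on $W\times\{r_0<|z|<r\}$ extends uniquely to $(W\times B_r)\setminus Y$.
\end{lem}

\begin{proof}
Uniqueness is the identity theorem, so it suffices to work over a polydisc $W'\Subset W$. Let $a\ge0$ be least such that the section extends to $W'\times\{a<|z|<r\}$, and suppose that $a>0$. Take $c<a<b$, with $b$ and $c$ close to $a$. The caps $C$ of $B_b$ with constant $c$ are then small. By compactness, $W'\times\{c<|z|<b\}$ is covered by convex open sets $W''\times C$ on each of which $\cN$ is the kernel of a morphism of free modules.

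By Hartogs' theorem, holomorphic functions on $W''\times(C\cap\{|z|>a\})$ extend to $W''\times C$. So does our section, by Lemma~\ref{growth}(ii). These extensions agree on overlaps, since every nonempty overlap is convex and meets $\{|z|>a\}$. This contradicts the choice of $a$. Thus $a=0$, and the remaining set $\{z=0\}\setminus Y$ has codimension two.
\end{proof}

\begin{prop}\label{sections}
Let $\cN$ be reflexive on $(W\times B_{r'})\setminus Y$ and locally free along $\{0\}\times S_r$, where $0<r<r'$. After shrinking $W$, there is a morphism $\cA^p\to\cN$ on $(W\times B_r)\setminus Y$ which is surjective along $\{0\}\times S_s$ for all $s<r$ close to $r$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{comm}]
By induction on $\dim Y$, it is enough to work near a smooth point of $Y$. So let $Z$ be a neighbourhood of $0\in\C^m$ and let $Y$ be linear. By Lemma~\ref{free}, $\cN$ is locally free outside a countable union $\Sigma$ of submanifolds of $Z\setminus Y$ of codimension at least two. By Sard's theorem, almost every two-plane through $0$ is transversal to these submanifolds, and so meets $\Sigma$ in a countable set. Choose such a plane meeting $Y$ only at $0$. Take linear coordinates in which the plane is $\{w=0\}$ and $Y\subset\{z=0\}$. Then $Y=Y_0\times\{0\}$, and $Y_0$ is a \emph{proper} subspace because $Y$ has codimension at least three. Choose a small $r$ such that $\{0\}\times S_r$ misses $\Sigma$.

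Proposition~\ref{sections}, applied to $\cN^*$, gives a morphism $\cA^p\to\cN^*$. Its kernel is reflexive, and it is locally free along $\{0\}\times S_{r_1}$ for $r_1<r$ close to $r$. We apply the proposition again to this kernel. After shrinking $W$ we obtain a complex
\[
\cA^q\xrightarrow{\ \varphi\ }\cA^p\longrightarrow\cN^*\longrightarrow0
\qquad\text{on }(W\times B_{r_1})\setminus Y,
\]
which is exact on a shell $W\times\{r_3<|z|<r_2\}$ with $r_2<r_1$.

The entries of $\varphi$ extend across $Y$. The kernel $\cN'$ of the transposed matrix is a reflexive module on $W\times B_{r_2}$, isomorphic to $\cN$ on the shell. By Lemma~\ref{hartogs}, applied to the $\chom$ sheaves, this isomorphism and its inverse extend to $(W\times B_{r_2})\setminus Y$ and remain inverse to each other. Hence $j_*\cN\simeq j_*j^{-1}\cN'\simeq\cN'$ near $0$.
\end{proof}

\section{Construction of sections}\label{sec:sections}

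In this section we prove Proposition~\ref{sections}. We may take $r=1$. We write $B=B_1$ and $S=S_1$, and $\sigma$ for the invariant probability measure on $S$. For an object $f$ depending on $(w,t)$, we write $f^\circ$ for its value at $w=0$, $t=0$.

\subsection{Two facts about the sphere}
The tangential Cauchy--Riemann operator on $S$ is the vector field
\[
\db=z_2\frac{\partial}{\partial\bar z_1}-z_1\frac{\partial}{\partial\bar z_2}.
\]
Its real and imaginary parts are infinitesimal rotations, so we may integrate by parts against $\sigma$. We apply it to continuous functions in the sense of distributions. The first fact is Lewy's extension theorem \cite{Lw}; for this form see \cite[Theorem 1]{Lu}.

\begin{thm}[Lewy]\label{lewy}
Let $C$ be a cap of $B$, and let $\omega\subset S$ be the open set cut out by the same half-space. A continuous function $f$ on $\omega$ with $\db f=0$ extends to a continuous function on $C\cup\omega$ which is holomorphic on $C$.
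\end{thm}

The maximum principle on the discs $\langle z,p\rangle=\mathrm{const}$ bounds the extension by $\sup_\omega|f|$. So it is unique and linear in $f$. If functions on $\omega$ and $\omega'$ agree on $\omega\cap\omega'$, their extensions agree on $C\cap C'$: this set is convex, and if nonempty it contains a small cap.

The second fact is a form of Henkin's formula \cite{H}. Let $H\subset C(S)$ be the closure of the holomorphic polynomials.

\begin{lem}\label{henkin}
There is a compact operator $G\colon L^5(S)\to C(S)$ such that $u-G\db u\in H$ for every smooth function $u$ on $S$.
\end{lem}

\begin{proof}
For $z,\zeta\in S$ put $\lambda=\langle z,\zeta\rangle$ and $\beta=\bar z_1\bar\zeta_2-\bar z_2\bar\zeta_1$. These functions are invariant under the diagonal action of $SU(2)$, and $|\lambda|^2+|\beta|^2=1$. For $0<s\le1$ set
\[
k_s=\frac{s\beta}{|1-s\lambda|^2},\qquad
e_s=\frac{1-s^2}{(1-s\bar\lambda)(1-s\lambda)^2}.
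\]
Both $1-s$ and $\frac12|1-\lambda|$ are at most $|1-s\lambda|$, while $|\beta|^2$ and $|z-\zeta|^2$ are at most $2|1-\lambda|$. So $|k_s|$ and $|e_s|\,|z-\zeta|$ are bounded by a fixed multiple of $|1-\lambda|^{-3/2}$. This function of $\zeta$ lies in $L^{5/4}(S)$, because $\lambda$ is uniformly distributed on the unit disc. Define
\[
Gf(z)=\int_Sk_1(z,\zeta)f(\zeta)\,d\sigma(\zeta).
\]
By invariance, $z\mapsto k_1(z,\cdot)$ is continuous with values in $L^{5/4}(S)$. So $G$ is compact, by H\"older's inequality and the Arzel\`a--Ascoli theorem.

In the variable $\zeta$ we have $\db\lambda=\bar\beta$, $\db\bar\lambda=0$ and $\db\beta=-\bar\lambda$. For $s<1$ this gives
\[
\db k_s=\frac{s^2-s\bar\lambda}{(1-s\bar\lambda)(1-s\lambda)^2}
=\frac1{(1-s\lambda)^2}-e_s .
\]
Multiply by $u(\zeta)-u(z)$ and integrate by parts. Since $\int(1-s\lambda)^{-2}d\sigma=1$, we find
\[
u(z)-\int k_s\,\db u\,d\sigma
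=\int\frac{u(\zeta)\,d\sigma}{(1-s\lambda)^2}-\int e_s\,\bigl(u(\zeta)-u(z)\bigr)\,d\sigma .
\]
The first term on the right is holomorphic for $|z|<1/s$, so it lies in $H$. As $s\to1$, both $k_s-k_1$ and $e_s|z-\zeta|$ tend to zero in $L^1(d\sigma(\zeta))$ by dominated convergence, and their norms do not depend on $z$. Thus $u-G\db u$ is a uniform limit of elements of $H$.
\end{proof}

Let $\psi$ be smooth on $S$ and let $f\in H$. Approximating $f$ by polynomials, we see that $\db(\psi f)=(\db\psi)f$ and that
\begin{equation}\label{toeplitz}
\tau_\psi f:=\psi f-G\bigl((\db\psi)f\bigr)\in H .
\end{equation}
The operator $\tau_\psi$ differs from multiplication by $\psi$ by a compact operator $H\to C(S)$. We use the same notation for matrices $\psi$.

\subsection{The boundary equation}
Let $\ell$ be the rank of $\cN$, and put $E=C(S)^\ell$. Choose finitely many small caps $C_i$ whose spherical parts $\omega_i$ cover $S$. After shrinking $W$, the module $\cN$ is free near each $\overline W\times\overline C_i$. Let $g_{ij}$ be the transition matrices, so that a section is a family of columns with $s_i=g_{ij}s_j$.

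Complex vector bundles on $S$ are smoothly trivial, since $\pi_2(GL_\ell(\C))=0$. So there are smooth invertible matrices $c_i$ on $\overline\omega_i$ with $c_i=g_{ij}^\circ c_j$. Take a smooth partition of unity $\chi_j$ subordinate to the $\omega_j$, and set
\[
\gamma_i=\sum_j\chi_j\,g_{ij}\,c_j .
\]
The entries of $\gamma_i$ lie in $\cA(W;C^1(\overline\omega_i))$ and have smooth coefficients. We have $\gamma_i=g_{ij}\gamma_j$ and $\gamma_i^\circ=c_i$. By Lemma~\ref{growth}(i), the $\gamma_i$ are invertible once $W$ is small. As $\db g_{ij}=0$, the matrices $\gamma_i^{-1}\db\gamma_i$ patch to a matrix $\alpha$ with entries in $\cA(W;C(S))$. Put
\begin{equation}\label{D}
D=\db+\alpha,\qquad\text{so that}\qquad \db(\gamma_iu)=\gamma_i\,Du .
\end{equation}

By a \emph{solution} we mean an element $u\in\cA(W';E)$ with $Du=0$, where $W'\subset W$ is some polydisc centred at $0$. Given a solution, apply Theorem~\ref{lewy} to each coefficient of $\gamma_iu$. Extension is linear and does not increase norms, so it preserves both holomorphy in $w$ and the growth condition. We get $s_i\in\cA(W'\times C_i)^\ell$ with $s_i=g_{ij}s_j$. The caps cover a shell $\{r_0<|z|<1\}$, so Lemma~\ref{hartogs} turns the $s_i$ into a section of $\cN$ on $(W'\times B)\setminus Y$. Each $s_i^\circ$ is continuous up to $\omega_i$, with boundary value $c_iu^\circ$.

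It is therefore enough to prove:
\begin{equation}\label{goal}
\text{for each $p\in S$, the values $u^\circ(p)$ of solutions $u$ span $\C^\ell$.}
\end{equation}
Indeed, by compactness finitely many solutions then span at every point of $S$. By continuity and Nakayama's lemma, the corresponding sections generate $\cN$ along $\{0\}\times S_s$ for $s<1$ close to $1$.

\subsection{A linear system of finite rank}
The operator $1+G\alpha^\circ$ on $E$ is Fredholm of index zero. Let $F$ be the $L^2$-orthogonal projection onto its kernel, followed by an isomorphism of the kernel with a complement of the image. Then $F$ has finite rank and $1+G\alpha^\circ+F$ is invertible. By Lemma~\ref{growth}(i), after shrinking $W$,
\[
L=1+G\alpha+F\quad\text{is invertible in }\cA(W;\operatorname{End}E).
\]
We look for solutions among the $\cA$-linear combinations of the series $L^{-1}h$ with $h\in H^\ell$. For $h\in E$ and $\phi\in C^\infty(S)^\ell$, let $T(h,\phi)$ be the value of the distribution $DL^{-1}h$ on $\phi$:
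\begin{equation}\label{T}
T(h,\phi)=\int_S(L^{-1}h)\cdot({}^{\mathrm t}\alpha\,\phi-\db\phi)\,d\sigma\ \in\ \cA(W).
\end{equation}

\begin{lem}\label{rank}
The matrix $\bigl(T(h,\phi)\bigr)$, with rows indexed by $h\in H^\ell$ and columns by $\phi\in C^\infty(S)^\ell$, has finite rank. That is, for some $d$ all its minors of size $d+1$ vanish.
\end{lem}

\begin{proof}
Let $W_d$ be the set of $w\in W$ at which all minors of size $d+1$ vanish in $\C[[t]]$. It is the common zero set of a family of holomorphic functions. We will show that the $W_d$ cover $W\setminus Y_0$. By Baire's theorem one of them then has an interior point, and so equals $W$.

Fix $w\in W\setminus Y_0$. For the rest of the proof everything is evaluated at $w$, and series in $t$ are formal. Since $\{w\}\times\overline B$ misses $Y$, the restrictions $\cF_k$ of the coherent $\cO$-modules $\cN/t^k\cN$ to the slice $\{w\}\times\C^2$ are coherent analytic sheaves near $\overline B$. By Cartan's Theorem A, $\cF_1$ is generated near $\overline B$ by finitely many sections, say $N$. By Theorem B these lift successively through the surjections $\cF_{k+1}\to\cF_k$.

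Write the lifts in the $i$-th frame and multiply by $\gamma_i^{-1}$. The results patch to a series $\psi=\sum\psi_kt^k$ of smooth $\ell\times N$ matrices on $S$. By \eqref{D} we have $D\psi=0$, and $\psi_0$ has rank $\ell$ everywhere. For $f\in H^N[[t]]$ it follows that $D(\psi f)=0$. Since $\alpha\psi=-\db\psi$, we also have
\begin{equation}\label{P}
(L-F)(\psi f)=Pf,\qquad P=\sum_kt^k\tau_{\psi_k}\colon H^N[[t]]\to H^\ell[[t]].
\end{equation}

Let $\psi'$ be a smooth right inverse of $\psi_0$. By \eqref{toeplitz}, the operator $\tau_{\psi_0}\tau_{\psi'}-1$ on $H^\ell$ is compact. So $H^\ell=\tau_{\psi_0}(H^N)+V$ with $V$ of finite dimension. Solving order by order in $t$ gives
\[
H^\ell[[t]]=P\bigl(H^N[[t]]\bigr)+V[[t]].
\]
Put $V'=V+\operatorname{Im}F$. By \eqref{P}, every $h\in H^\ell$ can be written as $L(\psi f)+h'$ with $h'\in V'[[t]]$, and then $DL^{-1}h=DL^{-1}h'$. All rows of our matrix therefore lie in a $\C[[t]]$-module with $\dim V'$ generators. Hence $w\in W_{\dim V'}$.
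\end{proof}

\subsection{Solving the system}
It remains to prove \eqref{goal}. Let $R=\cA_{W,0}$, a Noetherian local domain with maximal ideal $\fm=(w,t)$. Let $M\subset\prod_\phi R$ be the $R$-module generated by the rows $Th=(T(h,\phi))_\phi$, $h\in H^\ell$. By Lemma~\ref{rank} these rows span a space of finite dimension over the fraction field of $R$. So finitely many coordinates $\phi_1,\dots,\phi_d$ embed $M$ in $R^d$. By the Artin--Rees lemma, $M\cap\fm^\nu R^d\subset\fm M$ for some $\nu$. Consider the $\C$-linear map
\[
\theta\colon H^\ell\longrightarrow(R/\fm^\nu)^d,\qquad h\longmapsto Th \bmod\fm^\nu .
\]
It records finitely many Taylor coefficients in $(w,t)$ of the $T(h,\phi_i)$.

If $\theta h=0$, then $Th$ is a finite sum $\sum a_i\,Th_i$ with $a_i\in\fm$ and $h_i\in H^\ell$. On a polydisc where the $a_i$ are defined, put $u=L^{-1}(h-\sum a_ih_i)$. The value of $Du$ on any $\phi$ has zero germ at $0$, so it vanishes on this polydisc. Thus:
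\begin{equation}\label{lift}
\text{if $\theta h=0$, there is a solution $u$ with $u^\circ=(L^\circ)^{-1}h$.}
\end{equation}

Now fix $p\in S$ and $\eta\in\C^\ell$, and put $f_k(z)=\langle z,p\rangle^k\eta$. Then $f_k\in H^\ell$, $f_k(p)=\eta$, and $f_k\to0$ in $L^5$. Each Taylor coefficient of $L-1=G\alpha+F$ is bounded from the $L^5$ norm to the supremum norm. So each Taylor coefficient of
\[
L^{-1}f_k-f_k=-L^{-1}(L-1)f_k
\]
tends to zero uniformly on $S$. In particular $((L^\circ)^{-1}f_k)(p)\to\eta$, and $\theta f_k\to0$ by \eqref{T}.

Choose a linear right inverse $\kappa$ of $\theta$ on its finite-dimensional image. Then $f_k-\kappa\theta f_k$ lies in the kernel of $\theta$, and $\kappa\theta f_k\to0$ uniformly. By \eqref{lift} we obtain solutions $u_k$ with $u_k^\circ(p)\to\eta$. The span in \eqref{goal} is thus dense in $\C^\ell$, and so it equals $\C^\ell$. This proves Proposition~\ref{sections}, and with it Theorems~\ref{comm}, \ref{main} and~\ref{regular}.

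\section{Remarks and open problems}\label{sec:open}

If the growth condition is dropped throughout, the same proof gives the formal results \cite[Theorems 1.4 and 1.6]{KV}. If $t$ is omitted, sections~\ref{sec:comm} and~\ref{sec:sections} prove the classical extension theorem for reflexive $\cO$-modules on a manifold. The extension of submodules across codimension two \cite[Theorem 1.3]{KV} is a separate result, which we have neither used nor reproved.

Two questions from \cite{KV} are untouched by our method. One is whether every holonomic module has a global lattice, which would make that hypothesis in Theorem~\ref{main} unnecessary. The other is whether Theorem~\ref{regular} holds for microlocal perverse sheaves with coefficients in $\mathbb Z$ or in a field of positive characteristic.

\end{document}
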